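\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
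\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem*{conjecture*}{Conjecture}

\begin{document}
\title[The congruence subgroup problem for $\SU(2,1)$]{The congruence subgroup problem for arithmetic lattices in $\SU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre conjectured that arithmetic lattices in Lie groups of real rank one have infinite congruence kernel. For lattices in $\SU(n,1)$ defined by hermitian forms, this follows from the work of Kazhdan and Shimura on the first Betti number. The remaining arithmetic lattices in $\SU(2,1)$ come from division algebras. They include the fundamental groups of fake projective planes, and all their congruence subgroups have first Betti number zero. We prove that their congruence kernel is nevertheless infinite, which completes the proof of Serre's conjecture for $\SU(2,1)$. The same holds for a class of division algebra lattices in $\SU(n,1)$, for every even $n$. The non-congruence subgroups come from torsion classes, which we construct from theta series modulo $\ell$.
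\end{abstract}
\maketitle
\let\thefootnote\relax\footnotetext{AMS Subject Classification: 20H05, 11F75, 11G18, 22E40}

\section*{Introduction}
In this article $N\geq 3$ is an odd integer. Let $F$ be a totally real number field, $E/F$ a totally imaginary quadratic extension, and $D$ a central simple $E$-algebra of degree $N$ with an involution $*$ which is non-trivial on $E$ and trivial on $F$. Put $G=\SU(D,*)$. We assume that $G$ is isomorphic to $\SU(N-1,1)$ at one real place $\tau_0$ of $F$ and is compact at the others. An arithmetic subgroup $\Gamma\subset G(F)$ is then a lattice in $\SU(N-1,1)$. For $N=3$, every arithmetic lattice in $\SU(2,1)$ is commensurable with one of these. The {\it congruence kernel} $C(G)$ is defined by the exact sequence
$$1\lra C(G)\lra \widehat\Gamma\lra\overline\Gamma\lra 1,$$
where $\widehat\Gamma$ and $\overline\Gamma$ are the completions of $\Gamma$ with respect to all subgroups of finite index and with respect to congruence subgroups. It does not depend on $\Gamma$. Serre's conjecture on the congruence subgroup problem predicts an infinite congruence kernel in rank one (see \cite{PR} for a survey). In our setting it reads as follows.

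\begin{conjecture*}[Serre \cite{Se}]
The group $C(G)$ is infinite.
\end{conjecture*}

When $D=M_N(E)$, Kazhdan \cite{Ka} and Shimura \cite{Sh} used theta series to produce congruence subgroups with infinite abelianization, and the conjecture follows. For division algebras, this approach is ruled out by a theorem of Rogawski ($N=3$) and Clozel.

\medskip
\noindent{\bf Theorem} (\cite[Theorem 15.3.1]{Ro}, \cite{Cl}). {\it Suppose that $D$ is a division algebra and that each completion of $D$ is either split or a division algebra. Then $H^1(\Gamma,\C)=0$ for every congruence subgroup $\Gamma\subset G(F)$.}
\medskip

These lattices also have rigidity properties which are typical of higher rank \cite{Kl}, and so they have been regarded as possible exceptions to the conjecture. Lubotzky \cite{Lu} pointed out that a cocompact exception would give a hyperbolic group which is not residually finite. As far as we know, the conjecture had not been decided for any of them.

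\medskip
\noindent{\bf Main results, part (a):} {\it We prove Serre's conjecture for every arithmetic lattice in $\SU(2,1)$ (Corollary \ref{cor:su21}). More generally, let $N$ be odd and let $D$ be a division algebra whose non-zero local invariants are $\pm1/N$, which is automatic for $N=3$. We show that $C(G)$ has an infinite elementary abelian $\ell$-quotient for every prime $\ell$ outside an explicit finite set (Theorem \ref{thm:main}).}
\medskip

By the theorem of Rogawski and Clozel, these quotients come from torsion in the homology of congruence subgroups. The construction gives a lower bound for this torsion.

\medskip
\noindent{\bf Main results, part (b):} {\it For the same division algebras, we find congruence subgroups $\Gamma'\subset\Gamma$ of arbitrarily large index such that the logarithm of the order of the finite group $H_1(\Gamma',\Z)$ is at least a fixed positive power of $[\Gamma:\Gamma']$ (Corollary \ref{cor:torsion}).}
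\medskip

The group $G$ has no theta lifts from $\UU(1)$ in characteristic zero. We start instead on the totally definite group attached to $M_N(E)$. There we choose a theta series whose reduction modulo $\ell$ generates a generalized Steinberg representation at each place where $D$ ramifies. We then ramify the algebra at one place at a time, by alternating two steps. Uniformization by Drinfeld's symmetric space turns such an automorphic form into a class in $H^1$ of a ball quotient, for an algebra with one more ramified place. Restriction to the supersingular locus at an auxiliary inert prime turns this class back into an automorphic form on a definite group, without changing the algebra.

The alternation between definite and indefinite groups is modelled on the level raising arguments for Shimura curves of Ribet \cite{Ri} and Bertolini--Darmon \cite{BD}. Transfer of torsion classes between inner forms of $\mathrm{GL}_2$ was studied by Calegari--Venkatesh \cite{CV}, and Boyer \cite{Boy} has constructed torsion classes on unitary Shimura varieties by a different method.

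The article is arranged as follows. In \S\ref{sec:groups} we introduce the intermediate groups and the objects to be transferred between them. The theta series are constructed in \S\ref{sec:theta}. The two transfer steps occupy \S\ref{sec:drinfeld} and \S\ref{sec:ss}, and the main results are deduced in \S\ref{sec:main}.

\section{Unitary groups and their congruence towers}\label{sec:groups}
From now on $D$ is a division algebra, and we assume that {\it all non-zero local invariants of $D$ are $\pm1/N$}. We write $\A$ for the ring of {\it finite} adeles of $F$. A superscript $u$ or $p$ means that the place $u$, or the places above $p$, are omitted. For a finite place $v$ of $F$, let $\cO_v\subset F_v$ be the valuation ring, $\varpi_v$ a uniformizer and $q_v$ the order of the residue field.

Let $u_1,\dots,u_s$ be the places of $F$ above which $D$ ramifies. Then $s\geq1$, each $u_j$ splits in $E$, and the invariants of $D$ at the two places above $u_j$ are opposite. We fix a prime $\ell$ such that
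\begin{equation}\label{eq:ell}
\ell\ \nmid\ (N-1)\cdot\mathrm{disc}(E)\cdot\prod_{j=1}^s q_{u_j}(q_{u_j}-1).
\end{equation}
In particular $\ell$ is odd. The letter $k$ denotes a finite field of characteristic $\ell$.

\subsection{The intermediate groups}
For $0\leq i\leq s$, let $D_i$ be the central simple $E$-algebra of degree $N$ which has the same invariants as $D$ above $u_1,\dots,u_i$ and is split elsewhere. Thus $D_0=M_N(E)$, $D_s=D$, and $D_i$ is a division algebra for $i\geq1$. Each $D_i$ has involutions of the second kind over $F$, with arbitrarily prescribed signatures. Since $N$ is odd, such an involution is unique up to isomorphism at each finite place. By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PlR}, it is therefore determined up to $E$-isomorphism by its signatures.

Let $G_i^+$ be the special unitary group of $D_i$ with the same signatures as $G$, and let $G_i^-$ be the one which is compact at all real places. Then $G=G_s^+$. We call an isomorphism between local or adelic points of two such groups {\it standard} if it is induced by an $E$-linear isomorphism of local or adelic algebras with involution.

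For a ring $R$, let $\cA(G_i^-,R)$ be the space of locally constant $R$-valued functions on the compact set $G_i^-(F)\backslash G_i^-(\A)$. Let $\B$ be the unit ball in $\C^{N-1}$. For $i\geq1$ and a small compact open subgroup $K\subset G_i^+(\A)$, strong approximation gives
$$X_K:=G_i^+(F)\backslash\big(\B\times G_i^+(\A)/K\big)=\Gamma_K\backslash\B,\qquad \Gamma_K=G_i^+(F)\cap K.$$
This is a smooth projective variety with fundamental group $\Gamma_K$. We put
$$\cH(G_i^+,k):=\varinjlim_K H^1(X_K,k)=\varinjlim_K\Hom(\Gamma_K,k).$$
Both $\cA(G_i^-,k)$ and $\cH(G_i^+,k)$ are smooth representations of the corresponding adelic groups.

\begin{lemma}\label{lem:kernel}
There is an injection $\cH(G,k)\hookrightarrow\Hom_{\mathrm{cont}}(C(G),k)$.
\end{lemma}
\begin{proof}
Extend a homomorphism $\Gamma_K\to k$ to $\widehat\Gamma_K$ and restrict it to $C(G)$. If the restriction is zero, the homomorphism factors continuously through $\overline\Gamma_K$. It then vanishes on some $\Gamma_{K'}$, so it is zero in the limit.
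\end{proof}

\subsection{Hecke operators at inert places}
Let $G'$ be one of the groups $G_i^\pm$. For almost all places $v$ of $F$ which are inert in $E$, an integral model of $G'$ gives a hyperspecial subgroup $K_v\subset G'(F_v)$. It is the stabilizer of a self-dual lattice in a hermitian space over $E_v$. Choose a basis of the lattice in which the form is antidiagonal and put $t_v=\diag(\varpi_v,1,\dots,1,\varpi_v^{-1})$. Let $T_v$ be the Hecke operator of the double coset $K_vt_vK_v$. A standard isomorphism of adelic groups preserves $K_v$ and $T_v$ for almost all $v$.

The set $K_vt_vK_v/K_v$ consists of the self-dual lattices which meet the given one with colength one. There are $q_v$ of these for each isotropic line modulo $v$, so the degree of $T_v$ is
$$d_v=q_v\,(q_v^N+1)\,(1+q_v^2+q_v^4+\dots+q_v^{N-3}).$$
Put $a_v:=-d_v/q_v\in\Z$.

Let $\cP$ be the set of primes $p\equiv1\pmod\ell$ which are unramified in $E$ and whose Frobenius element in the Galois closure of $E$ is complex conjugation. As $\ell$ is unramified in $E$, the Chebotarev density theorem shows that $\cP$ is infinite. Every place $v$ of $F$ above a prime $p\in\cP$ is inert in $E$ and has $q_v=p$. Hence $d_v\equiv N-1\pmod \ell$, and by \eqref{eq:ell},
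\begin{equation}\label{eq:av}
a_v\neq d_v\ \text{ in } k\qquad\text{for } v\mid p,\ p\in\cP.
\end{equation}

\subsection{Steinberg systems}
Let $j>i$ and let $w$ be a place of $E$ above $u=u_j$. An isomorphism $D_i\otimes_EE_w\cong M_N(E_w)$ identifies $G_i^\pm(F_u)$ with $\SL_N(E_w)$. This gives an action on $P_w:=\PP^{N-1}(E_w)$. The other place above $u$ gives the dual projective space. Define the generalized Steinberg representation
$$\St_w:=C^\infty(P_w,k)/\{\text{constants}\}.$$
By the Skolem--Noether theorem, its isomorphism class is preserved by standard isomorphisms.

For a commutative ring $R$ and a smooth character $\varepsilon:E_w^\times\to R^\times$, let $I_w(\varepsilon,R)$ be the space of locally constant functions $f:E_w^N\setminus\{0\}\to R$ with $f(ax)=\varepsilon(a)f(x)$ for $a\in E_w^\times$. Thus $I_w(1,k)=C^\infty(P_w,k)$.

\begin{lemma}\label{lem:cyclic}
Let $f_0\in I_w(\varepsilon,R)$ be the function which equals $1$ on $\{1\}\times\cO_w^{N-1}$ and vanishes on the lines not meeting this set. Then $f_0$ generates $I_w(\varepsilon,R)$ as an $R[\SL_N(E_w)]$-module.
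\end{lemma}
\begin{proof}
Every element is a finite sum of functions whose support in $P_w$ lies in one coordinate chart, and $\SL_N(E_w)$ permutes these charts transitively. The functions supported in the chart $x_1\neq0$ form a copy of $C_c^\infty(E_w^{N-1},R)$. On this space, unipotent matrices give all translations, and diagonal matrices give arbitrarily strong contractions, multiplied by units of $R$. The translates of $f_0$ therefore span it.
\end{proof}

For each $j$ we fix a place $w_j$ of $E$ above $u_j$. The choice is arbitrary for now and will be specified in \S\ref{sec:drinfeld}. Put $S_i:=\bigotimes_{j>i}\St_{w_j}$, with $S_s=k$. By Lemma \ref{lem:cyclic}, $S_i$ is generated by one vector under $\prod_{j>i}G_i^\pm(F_{u_j})$.

\begin{definition}\label{def:system}
Let $M$ be a smooth representation of $G_i^\pm(\A)$ over $k$. A Steinberg system in $M$ is a non-zero linear map $\theta:S_i\to M$ such that
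\begin{enumerate}[(i)]
\item $\theta$ is equivariant for $\prod_{j>i}G_i^\pm(F_{u_j})$;
\item for almost all inert places $v$, the image of $\theta$ is fixed by $K_v$, and $T_v$ acts on it by $a_v$.
\end{enumerate}
\end{definition}

Our aim is to construct a Steinberg system in $\cH(G,k)$.

\section{Theta series modulo $\ell$}\label{sec:theta}
In this section $G'=G_0^-=\SU(V)$, where $V$ is a totally definite hermitian space of dimension $N$ over $E$. We identify the centre of $\UU(V)$ with the norm one torus $\UU(1)$.

Let $\mu$ be a unitary Hecke character of $E$ whose restriction to the ideles of $F$ is the quadratic character of $E/F$. Then $\mu|\cdot|_E^{1/2}$ is an algebraic Hecke character. Together with an additive character and a skew-hermitian line, $\mu$ determines a unitary Weil representation $\omega=\bigotimes_v\omega_v$ of the adelic points of $\UU(V)$, with a $\UU(V)(F)$-invariant theta functional $\Theta$. We recall the standard properties that we need (see \cite{GR}, \cite{Ku}, \cite{MVW}).

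\begin{enumerate}[(W1)]
\item At the real places, the Gaussian vector $\varphi_\infty$ is fixed by $\SU(V)$. The centre acts on it by a character $\chi_\infty$, and the $\chi_\infty$-eigenspace is $\C\varphi_\infty$.
\item Let $u$ split in $E$ and let $w$ be either place above it. Then $\omega_u$ has a model on $C_c^\infty(E_w^N)$ in which $\SL_N(E_w)$ acts by linear substitutions, and $z\in E_w^\times=\UU(1)(F_u)$ acts by $\varphi(x)\mapsto\alpha_w(z)\varphi(z^{-1}x)$. Here $\alpha_w=(\mu_w^{\pm1}|\cdot|^{-1/2})^N$, where the sign is a matter of convention.
\item For almost all inert $v$, the vectors of $\omega_v$ fixed by $\UU(V)(\cO_v)$ form a line, spanned by the distinguished unit vector $\varphi_v^0$. In the mixed model $C_c^\infty(E_v)\otimes\omega'_v$ attached to an isotropic line, the first factor of $\varphi_v^0$ is the characteristic function of $\cO_{E_v}$. The element $t_v$ acts on the first factor only, by $\varphi(x)\mapsto\mu_v(\varpi_v)q_v^{-1}\varphi(\varpi_vx)$.
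\end{enumerate}

For an automorphic character $\chi$ of $\UU(1)$ and a vector $\varphi$ of $\omega$, put
$$\theta_{\chi,\varphi}(g)=\int_{[\UU(1)]}\Theta\big(\omega(zg)\varphi\big)\chi(z)^{-1}\,dz,$$
where $[\UU(1)]$ is the compact adelic quotient. The following is a special case of the non-vanishing theorem given by the Rallis inner product formula.

\begin{theorem}[\cite{Li}]\label{thm:li}
Let $\chi$ be an automorphic character of $\UU(1)$ with archimedean component $\chi_\infty$. Then $\theta_{\chi,\varphi}\neq0$ for some $\varphi$ with archimedean component $\varphi_\infty$.
\end{theorem}

Indeed, since $N>2$ we are in the convergent range, where the global lift is non-zero if all local lifts are. The local lifts are non-zero at the real places by (W1), and at the finite places because $V$ is isotropic there.

\begin{proposition}\label{prop:theta}
For some finite field $k$ of characteristic $\ell$, there is a Steinberg system in $\cA(G_0^-,k)$.
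\end{proposition}
\begin{proof}
Fix an isomorphism $\C\cong\overline\Q_\ell$. We first choose $\chi$. The archimedean points of $\UU(1)$ form a closed subgroup of $[\UU(1)]$, so $\chi_\infty$ extends to an automorphic character $\chi_0$. Each $\alpha_{w_j}\chi_{0,u_j}^{-1}$ is a local component of an algebraic Hecke character, and $u_j\nmid\ell$. Its values are therefore $\ell$-adic units. Let $\beta_j$ be the Teichm\"uller lift of its reduction, a character of $E_{w_j}^\times$ of finite order. By the Grunwald--Wang theorem (with no condition on the order), there is a Hecke character $\beta$ of $E$ of finite order whose components at $w_j$ and $\overline w_j$ are $\beta_j$ and $1$, for every $j$. Put $\chi=\chi_0\cdot\beta|_{\UU(1)}$. Then $\chi$ has archimedean component $\chi_\infty$, and each character
$$\varepsilon_j:=\alpha_{w_j}\chi_{u_j}^{-1}$$
has trivial reduction.

By Theorem \ref{thm:li}, after translating $\varphi$, there is a pure tensor $\varphi$ with archimedean component $\varphi_\infty$ and $\theta_{\chi,\varphi}(1)\neq0$. By (W1), the restriction of $\theta_{\chi,\varphi}$ to $G'(\A)$ lies in $\cA(G',\C)$. We now vary the components of $\varphi$ at $u_1,\dots,u_s$ and keep the others fixed. In the $j$-th variable, the resulting map factors through the largest quotient of $C_c^\infty(E_{w_j}^N)$ on which the centre acts by $\chi_{u_j}$. Since $\alpha_{w_j}$ is not unitary, it differs from $\chi_{u_j}$. So this quotient does not change if we restrict to functions vanishing at the origin, and the map $\varphi\mapsto\int\varepsilon_j(z)\varphi(z^{-1}x)\,d^\times z$ identifies it with $I_{w_j}(\varepsilon_j,\C)$. We obtain a non-zero equivariant map
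$$\widetilde\theta:\bigotimes_{j=1}^s I_{w_j}(\varepsilon_j,\C)\lra\cA(G',\C).$$

For almost all inert $v$ we have $\varphi_v=\varphi_v^0$, and $T_v\varphi_v^0$ is a multiple of $\varphi_v^0$ by (W3). As $\mu_v(\varpi_v)=-1$, the eigenvalue is
$$d_v\,\langle\omega_v(t_v)\varphi_v^0,\varphi_v^0\rangle=-d_v/q_v=a_v.$$
Thus the image of $\widetilde\theta$ satisfies condition (ii) of Definition \ref{def:system}.

Let $f$ be the tensor product of the generators given by Lemma \ref{lem:cyclic}. The function $\widetilde\theta(f)$ is non-zero and takes finitely many values. Choose a finite extension of $\Q_\ell$ containing these values and those of the $\varepsilon_j$. Let $\cO$ be its ring of integers and $k$ its residue field. Rescale $\widetilde\theta$ so that $\widetilde\theta(f)$ is $\cO$-valued with non-zero reduction. By Lemma \ref{lem:cyclic}, $\widetilde\theta$ maps $\bigotimes_jI_{w_j}(\varepsilon_j,\cO)$ into $\cA(G',\cO)$. Its reduction is a non-zero equivariant map
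$$\theta:\bigotimes_{j=1}^sC^\infty(P_{w_j},k)\lra\cA(G',k),$$
whose image still satisfies condition (ii).

It remains to see that $\theta$ factors through $S_0$. Let $h$ be the image of a pure tensor whose $j$-th factor is constant. Then $h$ is invariant under the non-compact group $G'(F_{u_j})$, so it is constant by strong approximation. Hence $d_vh=T_vh=a_vh$ for almost all inert $v$, and $h=0$ by \eqref{eq:av}.
\end{proof}

\section{From definite groups to ball quotients}\label{sec:drinfeld}
In this section we fix $1\leq i\leq s$ and write $u=u_i$, $G^+=G_i^+$ and $G^-=G_{i-1}^-$. The group $G^+(F_u)$ is compact, while $G^-(F_u)\cong\SL_N(F_u)$.

Let $\Omega$ be Drinfeld's symmetric space over $F_u$, the complement in $\PP^{N-1}$ of all $F_u$-rational hyperplanes. For a small compact open subgroup $K^u\subset G^-(\A^u)$, put $\Delta=G^-(F)\cap K^u$. This is a torsion-free cocompact lattice in $\SL_N(F_u)$. By strong approximation,
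$$X'_{K^u}:=G^-(F)\backslash\big(\Omega\times G^-(\A^u)/K^u\big)=\Delta\backslash\Omega,$$
and this is a smooth projective variety over $F_u$. The next theorem is the only place where we use the hypothesis on the invariants of $D$.

\begin{theorem}[{Varshavsky \cite[First Main Theorem]{Va}}]\label{thm:va}
For a suitable identification of $G^-_{F_u}$ with $\SL_N$, there are an embedding $F_u\hookrightarrow\C$, a standard isomorphism $G^+(\A^u)\cong G^-(\A^u)$, and homeomorphisms
$$X_{G^+(F_u)K^u}\cong X'_{K^u}(\C)$$
for all small $K^u$, compatible with change of level and with the action of $G^+(\A^u)$.
\end{theorem}

\begin{remark}
{\rm The theorem is stated in \cite{Va} for groups of unitary similitudes. To get the form above, take maximal level at $u$ and restrict to one connected component of the tower. This component is stable under $G^+(\A^u)$ by strong approximation. On either side, the reduced norm of an element of the uniformizing group is a unit of $E$. By Chevalley's theorem \cite{Ch}, at deep enough level it is the $N$-th power of a unit which is as close to $1$ as we wish away from $u$. Division by the latter unit moves the element into $G^\pm(F)$ and does not change its action. So the two descriptions of the component are the towers in the statement.}
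\end{remark}

The set of $F_u$-rational hyperplanes, with its action of $G^-(F_u)$, is isomorphic to $P_w$ for one of the two places $w$ above $u$. {\it From now on, $w_i$ is this place.} Let $\overline\Omega$ be the base change of $\Omega$ to a completed algebraic closure of $F_u$.

\begin{theorem}[{Schneider--Stuhler \cite{SS}, see also \cite{Da}}]\label{thm:ss}
There is an isomorphism $H^1_{\text{\rm\'et}}(\overline\Omega,k)\cong\Hom_k(\St_{w_i},k)(-1)$, equivariant for $G^-(F_u)$ and for the absolute Galois group of $F_u$.
\end{theorem}

\begin{proposition}\label{prop:up}
If there is a Steinberg system in $\cA(G_{i-1}^-,k)$, then there is one in $\cH(G_i^+,k)$.
\end{proposition}
\begin{proof}
The spectral sequence of the covering $\overline\Omega\to\Delta\backslash\overline\Omega$ (see \cite[\S5]{SS}) gives a Galois equivariant exact sequence
$$0\to H^1(\Delta,k)\to H^1_{\text{\'et}}(\Delta\backslash\overline\Omega,k)\to H^1_{\text{\'et}}(\overline\Omega,k)^{\Delta}\to H^2(\Delta,k).$$
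Fix a geometric Frobenius element $\sigma$ in the Galois group of $F_u$. It acts trivially on the two outer terms and by $q_u$ on the third. By \eqref{eq:ell}, $q_u\neq1$ in $k$. Hence the last map is zero, and the $q_u$-eigenspace of $\sigma$ in the second term maps isomorphically onto the third.

Since $G^-(F)\backslash G^-(\A)/K^u=\Delta\backslash G^-(F_u)$, Frobenius reciprocity gives
$$\Hom_k(\St_{w_i},k)^\Delta=\Hom_{G^-(F_u)}\big(\St_{w_i},\cA(G^-,k)^{K^u}\big).$$
The transition maps and the action of $G^-(\A^u)$ on the tower $(X'_{K^u})$ are defined over $F_u$, so they commute with $\sigma$. Theorems \ref{thm:va} and \ref{thm:ss} and the comparison theorems for \'etale cohomology now give an injection
$$\varinjlim_{K^u}\Hom_{G^-(F_u)}\big(\St_{w_i},\cA(G^-,k)^{K^u}\big)\hookrightarrow\cH(G^+,k),$$
which is equivariant for $G^-(\A^u)\cong G^+(\A^u)$.

We have $S_{i-1}=\St_{w_i}\otimes S_i$, and $\St_{w_i}$ is generated by one vector. So a Steinberg system in $\cA(G^-,k)$ defines a non-zero map from $S_i$ to the left hand side. Its composite with the injection satisfies both conditions of Definition \ref{def:system}.
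\end{proof}

\section{From ball quotients to definite groups}\label{sec:ss}
In this section we fix $i\geq1$ and write $G^+=G_i^+$ and $G^-=G_i^-$. The two groups are now attached to the same division algebra $D_i$.

\subsection{The supersingular locus}
Let $\widetilde G$ be the $\Q$-group of unitary similitudes with rational multiplier corresponding to $G^+$. It belongs to a Shimura datum of PEL type, which is unramified at almost all primes. Let $p\in\cP$ be such a prime, large enough that $K_p:=\prod_{v\mid p}K_v$ is defined. Fix an isomorphism $\C\cong\C_p$.

By \cite[\S5]{Ko}, the moduli problem with hyperspecial level at $p$ gives a tower $\cS$ of smooth schemes over $W(\overline\FF_p)$, indexed by the levels away from $p$. These schemes are projective because $D_i$ is a division algebra. An element of a neat congruence subgroup of $\widetilde G(\Q)$ has multiplier $1$. Its reduced norm is then a root of unity, hence equal to $1$. So the varieties $X_K$, for a cofinal set of levels $K=K_pK^p$, are connected components of the complex fibres of $\cS$. Let $\cX=(\cX_K)$ be the corresponding tower of connected components of $\cS$. It is stable under $G^+(\A^p)$.

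By smooth and proper base change, $H^1(X_K,k)$ is also the first \'etale cohomology group of $\cX_K$ and of its special fibre. We regard its elements as \'etale $k$-torsors on $\cX_K$. Put
$$\cH^{(p)}:=\varinjlim_{K^p}H^1(X_{K_pK^p},k).$$
The group $K_p$ is generated by pro-$p$ subgroups, so it has no non-zero continuous homomorphism to $k$. By the inflation-restriction sequence, $\cH^{(p)}$ is a subspace of $\cH(G^+,k)$.

After Morita equivalence, the $p$-divisible group at a point of $\cS$ is a product of unitary $p$-divisible groups for $\Q_{p^2}/\Q_p$, one for each place of $F$ above $p$. The place determined by $\tau_0$, which we call $v$, has signature $(N-1,1)$. The other factors have definite signature, so they are rigid and supersingular. Let $Z_K$ be the supersingular locus in the special fibre of $\cX_K$. We use the following results.

\begin{enumerate}[(S1)]
\item The complement of $Z_K$ in the special fibre is a union of Ekedahl--Oort strata, which are smooth of dimensions $(N+1)/2,\dots,N-1$ (\cite{BW}, \cite{ViW}). These strata are affine, since $\cX_K$ is projective (\cite{Box}, \cite{GK}).

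\item \cite[Theorems 6.30 and 6.36]{RZ} The formal completion of $\cS$ along the supersingular locus is a finite disjoint union of towers
$$I(\Q)\backslash\big(\cM\times\widetilde G(\A^p_{\Q,f})/\widetilde K^p\big),$$
equivariantly for $\widetilde G(\A^p_{\Q,f})$. Here $\cM$ is the Rapoport--Zink formal scheme, and $I$ is the group of self-quasi-isogenies of a supersingular point, respecting the additional structures. On generic fibres, this description extends to all levels at $p$ and is compatible with the Hecke correspondences at $p$, which commute with $I(\Q_p)$.

\item The locus in $\cM$ where the multiplier of the quasi-isogeny has a given valuation is open and closed, and is a product over the places above $p$. When it is non-empty, its factor at $v$ is connected \cite{VW}.
\end{enumerate}

The group $I$ in (S2) is the similitude group of a central simple $E$-algebra of degree $N$ with a positive involution. Away from $p$, a level structure identifies this algebra with $D_i$, compatibly with the involutions. Above $p$ the algebra is split, because those places are inert. Hence the derived group of $I$ is $G^-$, and its embedding in $\widetilde G(\A^p_{\Q,f})$ is a standard isomorphism $G^-(\A^p)\cong G^+(\A^p)$.

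The correspondence $T_v$ changes neither the valuation of the multiplier nor the factors away from $v$. By (S3), it preserves the generic fibre of each connected component of $\cM$.

\begin{lemma}\label{lem:lefschetz}
Let $U_K\subset X_K^{\mathrm{an}}$ be the tube of $Z_K$ over $\C_p$. The restriction map $H^1(X_K,k)\to H^1_{\text{\rm\'et}}(U_K,k)$ is injective.
\end{lemma}
\begin{proof}
A smooth affine variety of dimension at least $2$ over $\overline\FF_p$ has $H^1_c(-,k)=0$, by Artin's vanishing theorem and Poincar\'e duality. Since $(N+1)/2\geq2$, it follows from (S1) and excision that $H_c^1$ of the complement of $Z_K$ vanishes. Thus $H^1(X_K,k)\to H^1_{\text{\'et}}(Z_K,k)$ is injective. As $\cX_K$ is smooth, the natural map $H^1_{\text{\'et}}(Z_K,k)\to H^1_{\text{\'et}}(U_K,k)$ is an isomorphism by \cite[\S3]{Be}.
\end{proof}

By a {\it chart} we mean a triple $(I,\cM^0,g)$ with the following properties: $I$ belongs to one of the towers in (S2), $\cM^0$ is a connected component of $\cM$, $g\in\widetilde G(\A^p_{\Q,f})$, and the map $\iota_g:x\mapsto[x,g]$ sends $\cM^0$ into $\cX$ at every level. A chart gives a pullback map
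$$\iota_g^*:\cH^{(p)}\lra H^1_{\text{\'et}}(\cM^0,k).$$
The transition maps of $\cX$ are surjective. So for small $K$, every connected component of the completion of $\cX_K$ along $Z_K$ is the image of a chart. This image is $\Delta\backslash\cM^0$, for a subgroup $\Delta\subset I(\Q)$ acting freely and properly discontinuously.

\begin{lemma}\label{lem:degree}
Let $c\in\cH^{(p)}$. If $\iota_g^*c=0$ for every chart, then $T_vc=d_vc$.
\end{lemma}
\begin{proof}
Represent $c$ at a small level $K$. Let $\pr_1,\pr_2:X_{K\cap t_vKt_v^{-1}}\to X_K$ be the two finite \'etale maps defining $T_v$. Then
\begin{equation}\label{eq:hecke}
T_vc-d_vc=\pr_{1*}(\pr_2^*c-\pr_1^*c).
\end{equation}
Consider a component $\Delta\backslash\cM^0$ as above. The torsor $c$ becomes trivial on the connected formal scheme $\cM^0$. Its restriction to $\Delta\backslash\cM^0$ is therefore $\Delta\backslash(\cM^0\times k)$, where $\Delta$ acts on $k$ by translation through a homomorphism $\Delta\to k$.

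Let $M^0$ be the generic fibre of $\cM^0$ over $\C_p$. Since $T_v$ preserves $M^0$, it follows from (S2) that, over $\Delta\backslash M^0$, the maps $\pr_1$ and $\pr_2$ are the quotients by $\Delta$ of two $\Delta$-equivariant maps $M^1\to M^0$, for a finite \'etale cover $M^1$ of $M^0$. Both $\pr_1^*c$ and $\pr_2^*c$ then restrict to the torsor $\Delta\backslash(M^1\times k)$. So the class \eqref{eq:hecke} vanishes on $\Delta\backslash M^0$. The tube $U_K$ is the disjoint union of these spaces, and we conclude by Lemma \ref{lem:lefschetz}.
\end{proof}

\subsection{Construction of automorphic forms}

\begin{proposition}\label{prop:down}
If there is a Steinberg system in $\cH(G_i^+,k)$, then there is one in $\cA(G_i^-,k)$.
\end{proposition}
\begin{proof}
Let $\theta:S_i\to\cH(G^+,k)$ be a Steinberg system, and let $c\neq0$ be the image of a generator of $S_i$. Choose $p\in\cP$ so large that the preceding discussion applies, that $c\in\cH^{(p)}$, and that $T_vc=a_vc$ for all $v\mid p$. No $u_j$ lies above $p$, so the whole image of $\theta$ is contained in $\cH^{(p)}$.

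By \eqref{eq:av} and Lemma \ref{lem:degree}, there is a chart $(I,\cM^0,g)$ with $\iota_g^*c\neq0$. The reduced scheme of $\cM^0$ is locally of finite type. It is an increasing union of connected closed subschemes, each a finite union of irreducible components. A torsor which is trivial on all of these is trivial, since the trivializations can be normalized at one point and glued. So $\iota_g^*c$ is non-zero on one such subscheme $Y$. Choose a linear form $\lambda$ on $H^1_{\text{\'et}}(Y,k)$ with $\lambda(\iota_g^*c|_Y)\neq0$.

The scheme $Y$ is of finite type, so the universal quasi-isogeny and its inverse have bounded denominators on $Y$. Hence a sufficiently small compact open subgroup $K'_p\subset\prod_{v\mid p}G^-(F_v)$ acts as the identity on $Y$.

Let $h\in G^-(\A^p)$. Then $g^{-1}hg\in G^+(\A^p)$ preserves $\cX$, so $(I,\cM^0,hg)$ is again a chart. For $c'\in\cH^{(p)}$, define
$$\Phi(c')(h):=\lambda\big(\iota_{hg}^*c'|_Y\big).$$
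For $\gamma\in G^-(F)\cap K'_p$ and $y\in Y$, we have $[y,\gamma hg]=[\gamma^{-1}y,hg]=[y,hg]$. Thus $\Phi(c')$ is a function on
$$(G^-(F)\cap K_p')\backslash G^-(\A^p)=G^-(F)\backslash G^-(\A)/K'_p,$$
where the equality holds by weak approximation. For $x\in G^+(\A^p)$ we have
$$\Phi(xc')(h)=\lambda\big(\iota_{hgx}^*c'|_Y\big)=\Phi(c')(h\cdot gxg^{-1}).$$
So $\Phi$ maps $\cH^{(p)}$ to $\cA(G^-,k)$, and it is equivariant for the standard isomorphism $x\mapsto gxg^{-1}$ from $G^+(\A^p)$ to $G^-(\A^p)$. Finally $\Phi(c)(1)\neq0$. Hence $\Phi\circ\theta$ is a Steinberg system.
\end{proof}

\section{The congruence kernel}\label{sec:main}
We now combine the results of the previous sections.

\begin{theorem}\label{thm:main}
Let $N\geq3$ be odd. Let $D$ be a central division algebra of degree $N$ over a CM field $E$, all of whose non-zero local invariants are $\pm1/N$. Let $G=\SU(D,*)$ have signature $(N-1,1)$ at one real place and be compact at the others. Then for every prime $\ell$ satisfying \eqref{eq:ell}, the group $C(G)$ has an infinite elementary abelian $\ell$-quotient. In particular, $C(G)$ is infinite and is not topologically finitely generated.
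\end{theorem}
\begin{proof}
Choose the places $w_j$ as in \S\ref{sec:drinfeld}. Proposition \ref{prop:theta} gives a Steinberg system for $G_0^-$. Apply Propositions \ref{prop:up} and \ref{prop:down} alternately, along the chain
$$G_0^-,\ G_1^+,\ G_1^-,\ G_2^+,\ \dots,\ G_{s-1}^-,\ G_s^+=G.$$
We obtain a non-zero class $c\in\cH(G,k)$ with $T_vc=a_vc$ for almost all inert $v$. By \eqref{eq:av},
\begin{equation}\label{eq:notinv}
c \text{ is not } G(F_v)\text{-invariant, for almost all } v \text{ above primes of } \cP.
\end{equation}
For such $v$, the group $G(F_v)$ has no proper open normal subgroup. It therefore acts trivially on every finite-dimensional smooth representation. Hence $\cH(G,k)$ is infinite-dimensional. By Lemma \ref{lem:kernel}, so is $\Hom_{\mathrm{cont}}(C(G),\FF_\ell)$.
\end{proof}

\begin{corollary}\label{cor:su21}
Every arithmetic lattice in $\SU(2,1)$ has infinite congruence kernel.
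\end{corollary}
\begin{proof}
Such a lattice comes from an algebra $D$ of degree $3$. If $D$ is a division algebra, its non-zero invariants are $\pm1/3$ and Theorem \ref{thm:main} applies. Otherwise $D=M_3(E)$. In that case some congruence subgroup has infinite abelianization (\cite{Ka}, \cite{Sh}), whereas its congruence completion has finite abelianization.
\end{proof}

\begin{corollary}\label{cor:torsion}
Let $G$ and $\ell$ be as in Theorem \ref{thm:main}. There are a congruence subgroup $\Gamma\subset G(F)$ and infinitely many places $v$ such that the principal congruence subgroup $\Gamma(v^2)\subset\Gamma$ satisfies
$$\dim_{\FF_\ell}H_1(\Gamma(v^2),\Z)\otimes\FF_\ell\ \geq\ q_v-1\ \gg\ [\Gamma:\Gamma(v^2)]^{1/(2N^2-2)}.$$
\end{corollary}
\begin{proof}
Represent the class $c$ above at a level $K$ and put $\Gamma=\Gamma_K$. Let $v$ be as in \eqref{eq:notinv}, with $K=K_vK^v$, and let $K(v^2)\subset K$ be the kernel of reduction modulo $v^2$. Since $K(v^2)\subset t_vKt_v^{-1}$, the class $t_vc$ comes from $W:=H^1(\Gamma(v^2),k)$.

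Let $x:F_v\to G(F_v)$ be the long root subgroup, normalized so that $x^{-1}(K_v)=\cO_v$ and $t_vx(b)t_v^{-1}=x(\varpi_v^2b)$. Suppose that $x(\cO_v)$ acts trivially on $W$. Then the stabilizer of $c$ contains $x(\varpi_v^{-2}\cO_v)$, so it is strictly larger than the maximal compact subgroup $K_v$. A non-compact open subgroup of $G(F_v)$ is the whole group \cite{Pr}, and this contradicts \eqref{eq:notinv}.

As $v\nmid\ell$, it follows that a non-trivial character of $x(\cO_v)$ occurs in $W\otimes_k\overline k$. The diagonal torus of $K_v$ acts on $x(\cO_v)$ through all of $\cO_v^\times$, so at least $q_v-1$ distinct characters occur. This proves the first inequality. The second holds because $\dim G=N^2-1$.
\end{proof}

The groups $H_1(\Gamma(v^2),\Z)$ are finite by the theorem of Rogawski and Clozel, so Corollary \ref{cor:torsion} gives part (b) of the main results.

\begin{example}
{\rm The fundamental group of every fake projective plane comes from a division algebra of degree $3$ (\cite{Kl}, \cite{PY}, \cite{CS}), so Theorem \ref{thm:main} applies to it. For Mumford's fake projective plane, $F=\Q$, $E=\Q(\sqrt{-7})$, and $D$ ramifies exactly at the two places above $2$ (see \cite{Kat}). Here condition \eqref{eq:ell} says that $\ell\neq2,7$.}
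\end{example}

\begin{remark}
{\rm We do not settle the conjecture for all arithmetic lattices in $\SU(n,1)$ when $n\geq3$. For local invariants other than $\pm1/N$, there is no uniformization by $\Omega$. For even $N$, the group $I$ of \S\ref{sec:ss} differs from $\widetilde G$ at the auxiliary prime as well, so the chain of groups used above is not available.}
\end{remark}

\end{document}
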